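\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Divergence on average in rank one]{On the Hausdorff dimension of trajectories that diverge on average in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
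Let $G$ be a connected semisimple Lie group of real rank one with finite center, let $p$ and $q$ be the multiplicities of its restricted roots $\alpha$ and $2\alpha$, and let $\Gamma$ be a non-uniform lattice in $G$. We prove that the points of $\Gamma\backslash G$ whose trajectories under the diagonal flow diverge on average form a set of Hausdorff and packing codimension
\[
\max\left\{\frac p2,\ \frac{p+2q}{4}\right\}.
\]
This closes the gap between the bounds of Kadyrov and Pohl [Ergodic Theory Dynam. Systems \textbf{37} (2017), 539--563]. It also disproves their conjectured value $(p+q)/2$ for every complex, quaternionic and octonionic hyperbolic lattice with cusps. We apply the construction to divergent trajectories on products of such spaces.
\end{abstract}

\maketitle

\section{Introduction}

In 1985, Dani \cite{Dan} related the singular systems of Diophantine approximation to divergent trajectories on homogeneous spaces. Let $\Gamma$ be a lattice in a Lie group $G$ and let $(a_t)$ be a one-parameter subgroup. The trajectory of $x\in\Gamma\backslash G$ is \textit{divergent} if $xa_t$ eventually stays outside each compact set as $t\to+\infty$. It \textit{diverges on average} if
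\[
\lim_{T\to\infty}\frac1T\,\bigl|\{t\in[0,T]: xa_t\in K\}\bigr|=0
\]
for every compact set $K\subset\Gamma\backslash G$. Denote by $\cD$ the set of points whose trajectories diverge on average.

For an ergodic flow $\cD$ is a null set, and one asks for its Hausdorff dimension with respect to a Riemannian metric. The model result is that of Good \cite{Goo}: the real numbers whose partial quotients tend to infinity form a set of dimension $1/2$. For the flow on the space of lattices attached to $m\times n$ matrices, $\cD$ has codimension $mn/(m+n)$. The upper bound for the dimension was proved in \cite{KKLM} and the lower bound in \cite{DFSU}. In these cases the flow expands its unstable leaves conformally.

In this article $G$ is a connected semisimple Lie group of real rank one with finite center, $\Gamma$ is a non-uniform lattice, and $(a_t)$ is a nontrivial $\bR$-diagonalizable one-parameter subgroup. Let $p\geq1$ and $q\geq0$ be the multiplicities of the restricted roots $\alpha$ and $2\alpha$. The unstable leaves have dimension $p+q$, and the expansion is conformal only if $q=0$.

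Building on \cite{EKP}, Kadyrov and Pohl \cite{KP} proved that $\cD$ has codimension $p/2$ if $q=0$, and that otherwise
\[
\frac{p+2q}{4}\leq\dim G-\dim_H\cD\leq\frac p2+q .
\]
They conjectured that the codimension is always half the dimension of the unstable leaves, that is, $(p+q)/2$. The corresponding question for the visual metric on the boundary was answered by Riquelme and Velozo \cite{RV}, in the generality of pinched negative curvature. When $q>0$, the visual dimension of a set does not determine its Riemannian dimension. We compute the latter for $\cD$.

\begin{thm}\label{main}
Let $G$, $\Gamma$ and $(a_t)$ be as above. Then
\[
\dim_H\cD=\dim_P\cD=\dim G-c(G),\qquad c(G):=\max\left\{\frac p2,\ \frac{p+2q}{4}\right\},
\]
where $\dim_H$ and $\dim_P$ denote the Hausdorff and packing dimensions.
\end{thm}

Thus the conjecture fails whenever $q>0$. The table lists the values according to the symmetric space of $G$.
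\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|c|c}
\text{symmetric space} & (p,q) & c(G) & (p+q)/2\\ \hline
\HH^n_{\bR},\ n\geq2 & (n-1,0) & (n-1)/2 & (n-1)/2\\
\HH^n_{\mathbb C},\ n\geq2 & (2n-2,1) & n-1 & n-1/2\\
\HH^n_{\mathbb H},\ n\geq3 & (4n-4,3) & 2n-2 & 2n-1/2\\
\HH^2_{\mathbb H} & (4,3) & 5/2 & 7/2\\
\HH^2_{\mathbb O} & (8,7) & 11/2 & 15/2
\end{array}
\]

The main point is the lower bound for the dimension. The boundary of the symmetric space, with one point removed, is a nilpotent group $N$ with $p$ horizontal and $q$ central directions. A cusp excursion is described by a point of a lattice in $N$. Many of these lattice points have the same horizontal coordinate. However, the passage from one excursion to the next involves an inversion of $N$. We show that, up to constants, the inversion spreads the horizontal coordinates as evenly as possible at the relevant scale (Proposition \ref{select}). The proof does not use arithmeticity of $\Gamma$.

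Our fractal set is a non-autonomous version of the sets of continued fractions with large digits; see \cite{LV} for continued fractions on the Heisenberg group. Trees of anisotropic boxes, pruned by counting short dual vectors, were used for weighted singular vectors in \cite{LSST,KiP}. The count of pairs in Section \ref{sec3} is an argument of the type introduced by C\'ordoba \cite{Cor} for Kakeya sets.

In rank one, a divergent trajectory must run straight into a cusp \cite{Dan}. On a product there are many others, since the factors can take turns in their cusps. Their dimension was found by Cheung \cite{Che} for products of modular surfaces, by Yang \cite{Yan} for products of real hyperbolic manifolds of equal dimension with equal speeds, and in \cite{AGMS} for weighted products of spaces of lattices. Put
\[
c_-(G)=\frac p2\quad\text{if }q=0,\qquad c_-(G)=\frac{p+2q}{4}\quad\text{if }q>0 .
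\]

\begin{thm}\label{product}
Let $k\geq2$, and let $G_i$, $\Gamma_i$, $(a^{(i)}_t)$ be as in Theorem \ref{main} for $i=1,\dots,k$, with no relation between the speeds of the flows. The set of points of $\prod_i\Gamma_i\backslash G_i$ with divergent trajectory under $(a^{(1)}_t,\dots,a^{(k)}_t)$ has Hausdorff codimension at least $\min_ic_-(G_i)$ and at most $\min_ic(G_i)$.
\end{thm}

The table shows when $c_-(G)=c(G)$, and gives the following consequence.

\begin{cor}
Suppose that each symmetric space in Theorem \ref{product} is a real hyperbolic space or one of the planes $\HH^2_{\mathbb C}$, $\HH^2_{\mathbb H}$, $\HH^2_{\mathbb O}$. Then the points with divergent trajectory form a set of Hausdorff codimension $\min_ic(G_i)$.
\end{cor}

If some factor is modelled on $\HH^n_{\mathbb C}$ or $\HH^n_{\mathbb H}$ with $n\geq3$, the two bounds in Theorem \ref{product} may differ. We do not determine the exact value in that case.

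\medskip
\textit{Structure of the paper.} Section \ref{sec2} transfers the problem to the boundary and gives a lower bound for the dimension of certain fractal sets in $N$. Section \ref{sec3} contains the lattice point counting. The lower bounds are proved in Section \ref{sec4}. In Section \ref{sec5} we prove the upper bounds and deduce both theorems.

\medskip
\textit{Convention.} We write $A\ll B$ if $A\leq CB$ for some constant $C$, and $A\asymp B$ if also $B\ll A$. Unless stated otherwise, implied constants depend only on $G$, $\Gamma$ and the choices fixed in the text.

\section{Boundary geometry and Hausdorff dimension}\label{sec2}

\subsection{The boundary}

Let $\HH$ be the symmetric space of $G$. We use the following standard model, for which we refer to \cite{CDKR1,CDKR2}.

The boundary of $\HH$ is $N\cup\{\infty\}$. Here $N=\fv\oplus\fz$, where $\fv$ and $\fz$ are Euclidean spaces of dimensions $p$ and $q$, and the group law is
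\[
(X,Z)(X',Z')=\bigl(X+X',\,Z+Z'+\tfrac12[X,X']\bigr).
\]
The skew-symmetric maps $J_Z$ defined by $\ip{J_ZX}{X'}=\ip{Z}{[X,X']}$ satisfy $J_Z^2=-|Z|^2$. For nonzero $X\in\fv$, the subspace
\[
\bF X:=\bR X\oplus\{J_ZX:Z\in\fz\}
\]
has dimension $q+1$ and is invariant under every $J_Z$. Write $Y_V$ for the orthogonal projection of $Y$ to a subspace $V$. Then
\begin{equation}\label{proj}
|X|^2\,|Y_{\bF X}|^2=\ip XY^2+|[X,Y]|^2 .
\end{equation}

For $x=(X,Z)$ put $\pi(x)=X$ and $\|x\|=(|X|^4/16+|Z|^2)^{1/4}$. Then $d(x,y)=\|x^{-1}y\|$ is a left-invariant metric \cite{Cyg}. We denote its closed balls by $B(x,r)$. Put
\[
\rho=\frac p2+q,\qquad \kappa=\min\{\rho,p\}.
\]
The Lebesgue measure of $B(x,r)$ is a constant times $r^{2\rho}$. The \textit{dimension} of a subset of $N$ always refers to the Euclidean metric of $\fv\oplus\fz$, which is locally equivalent to any Riemannian metric on the boundary.

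A \textit{similarity} of ratio $\lambda$ is a composition of a left translation $\tau_x$, an orthogonal automorphism of $N$ preserving $\fv$ and $\fz$, and the dilation $\delta_\lambda(X,Z)=(\lambda X,\lambda^2Z)$. It multiplies both $d(x,y)$ and $|\pi(x)-\pi(y)|$ by $\lambda$.

After scaling the metric of $\HH$, we have $\HH=N\times\bR$, where $t\mapsto(x,t)$ is a unit speed geodesic from $\infty$ to $x$. The isometries fixing $\infty$ are the maps $(x,t)\mapsto(sx,t-\log\lambda)$, where $s$ is a similarity of ratio $\lambda$. There is also an involutive isometry $\iota$ exchanging $0$ and $\infty$, the \textit{inversion}. On the boundary it is given by
\[
\iota(x)=\|x\|^{-4}\Bigl(-\bigl(\tfrac14|X|^2-J_Z\bigr)X,\ -Z\Bigr),
\]
and it satisfies $\|\iota x\|=\|x\|^{-1}$ and $d(\iota x,\iota y)=d(x,y)/(\|x\|\|y\|)$. The last coordinate of $\iota(x,t)$ is
\begin{equation}\label{invt}
t+\tfrac12\log\Bigl(\bigl(e^{-2t}+\tfrac14|X|^2\bigr)^2+|Z|^2\Bigr).
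\end{equation}

Put $\Phi=\pi\circ\iota$. Let $g$ be an isometry with $\eta=g^{-1}\infty\in N$. Then $g=s\iota\tau_\eta^{-1}$ for a similarity $s$, whose ratio we denote by $\lambda(g)$. Hence, for $x,y\in N\smallsetminus\{\eta\}$,
\begin{gather}
d(gx,g\infty)=\frac{\lambda(g)}{d(x,\eta)},\qquad d(gx,gy)=\frac{\lambda(g)\,d(x,y)}{d(x,\eta)\,d(y,\eta)},\label{mob}\\
|\pi(gx)-\pi(gy)|=\lambda(g)\,\bigl|\Phi(\eta^{-1}x)-\Phi(\eta^{-1}y)\bigr|.\label{hor}
\end{gather}
The first identity shows that $\lambda(g^{-1})=\lambda(g)$.

\begin{lem}\label{compare}
Let $0<r\leq1$, and consider balls centered in a fixed bounded subset of $N$, on which the implied constants may depend.
\begin{enumerate}
\item A $d$-ball of radius $r$ is covered by $O(1)$ Euclidean balls of radius $r$, and by $O(r^{-p})$ Euclidean balls of radius $r^2$.
\item A Euclidean ball of radius $r$ has $d$-diameter $O(r^{1/2})$, and it is covered by $O(r^{-q})$ $d$-balls of radius $r$.
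\end{enumerate}
\end{lem}

\begin{proof}
Left translations by elements of a bounded set are uniformly bi-Lipschitz affine maps. So we may assume that the center is $0$. The ball $B(0,r)$ is comparable to the box $\{|X|\leq r,\ |Z|\leq r^2\}$, and all the assertions follow. For the last one, use translates of this box by elements of $\fz$.
\end{proof}

\subsection{Horoballs}

We replace $\Gamma$ by its image in the isometry group of $\HH$. By \cite{GR}, there is a $\Gamma$-invariant family of pairwise disjoint open horoballs such that $\Gamma$ acts cocompactly on the complement of their union. We call their base points \textit{cusp points}; they are dense in the boundary. After a conjugation, one of these horoballs is $\{t<0\}$, based at $\infty$. Then $L=\Gamma\cap N$ is a cocompact lattice in $N$. Consequently $\Lambda=\pi(L)$ and $L\cap\fz$ are lattices in $\fv$ and $\fz$ \cite[Chapter II]{Rag}.

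The horoball at a cusp point $\zeta\in N$ has the form $\tau_\zeta\delta_r\iota\{t<0\}$ for a unique $r=r_\zeta>0$, its \textit{size}. If $\zeta=g\infty$ with $g\in\Gamma$, then $r_\zeta=\lambda(g)$. Let $h_\zeta$ be the signed distance to the boundary of this horoball, taken positive inside. By \eqref{invt},
\begin{equation}\label{depth}
h_\zeta(x,t)=\log r_\zeta-t-2\log\max\{e^{-t},d(x,\zeta)\}+O(1).
\end{equation}

Let $h$ be the distance to the complement of the union of all the horoballs. It is $1$-Lipschitz, it equals $h_\zeta$ on the horoball at $\zeta$, and it descends to a proper function on $\Gamma\backslash\HH$. By homogeneity, there is a constant $C_0$ such that
\begin{equation}\label{lip}
\dist_{\HH}\bigl((x,t),(y,t')\bigr)\leq|t-t'|+C_0\qquad\text{whenever }d(x,y)\leq e^{-t}.
\end{equation}
Define
\[
\Theta_H(\xi,T)=\bigl|\{t\in[0,T]:h(\xi,t)\geq H\}\bigr|,
\]
and let $E$ be the set of $\xi\in N$ such that $\Theta_H(\xi,T)/T\to1$ as $T\to\infty$ for every $H$.

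Fix a point $o$ on the axis of $(a_t)$. For $g\in G$, let $g^+$ be the endpoint of the geodesic ray $(ga_to)_{t\geq0}$. Unit speed rays with the same endpoint stay at bounded distance, so $\Gamma g\in\cD$ if and only if $g^+\in E\cup\{\infty\}$. The map $g\mapsto g^+$ is a smooth fibration, and $p+q-c(G)=(\rho+\kappa)/2$. Therefore Theorem \ref{main} follows from the inequalities
\begin{equation}\label{goal}
\dim_PE\leq\frac{\rho+\kappa}{2}\leq\dim_HE .
\end{equation}

\subsection{Trees and a lower bound}

Let $\cT$ be a rooted tree in which every vertex has a finite nonzero number of children, and let $\cT_n$ be the set of vertices at distance $n$ from the root. Suppose that each vertex $\omega$ carries a nonempty compact set $\beta(\omega)\subset N$ which contains the sets of its children. Put
\[
\cF=\bigcap_{n\geq0}\ \bigcup_{\omega\in\cT_n}\beta(\omega).
\]

\begin{thm}\label{tree}
Let $R_n=R_0+n$ with $R_0\geq2$. Suppose that there are numbers $\lambda(\omega)>0$ such that the following hold uniformly in $n$ and $\omega\in\cT_n$.
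\begin{enumerate}
\item The set $\beta(\omega)$ has $d$-diameter $\ll\lambda(\omega)$, and $\lambda(\omega')\asymp\lambda(\omega)R_n^{-2}$ for every child $\omega'$ of $\omega$.
\item The vertex $\omega$ has $\gg R_n^{2\rho}$ children, and their sets are at $d$-distance $\gg\lambda(\omega)R_n^{-2}$ from each other.
\item For every ball $V\subset\fv$ of radius $\lambda(\omega)R_n^{-3}$, the proportion of children $\omega'$ such that $\pi(\beta(\omega'))$ meets $V$ is $\ll R_n^{-2\kappa}$.
\end{enumerate}
Then $\dim_H\cF\geq(\rho+\kappa)/2$.
\end{thm}

\begin{proof}
Let $\mu$ be the probability measure on $\cF$ which divides the mass of each vertex equally among its children. Put $S_n=2\sum_{j<n}\log R_j$. Then $n=o(S_n)$ and $S_{n+1}/S_n\to1$. By (1), we have $\lambda(\omega)=e^{-S_n+O(n+1)}$ for $\omega\in\cT_n$.

Fix $0<\eps<1$. Let $U$ be a Euclidean ball of radius $r=e^{-T}$ which meets $\cF$, with $T$ large. Let $l$ and $m$ be the largest integers with
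\[
S_l\leq(1-\eps)T/2\qquad\text{and}\qquad S_m\leq(1-\eps)T.
\]
Note that $l\leq m=o(T)$.

For $n<l$, the distance in (2) is at least $e^{-(1-\eps)T/2-o(T)}$. By Lemma \ref{compare}, this exceeds the $d$-diameter of $U$. Hence $U$ meets the set of at most one child of each $\omega\in\cT_n$. For $n<m$ and $\omega\in\cT_n$, we have $\lambda(\omega)R_n^{-3}\geq e^{-(1-\eps)T-o(T)}\geq r$. Hence (3) applies to a ball containing $\pi(U)$. Multiplying the proportions over all levels gives
\[
\begin{split}
\mu(U)&\leq e^{O(m)}\prod_{n<l}R_n^{-2\rho}\prod_{l\leq n<m}R_n^{-2\kappa}\\
&=e^{-\rho S_l-\kappa(S_m-S_l)+o(T)}=r^{(1-\eps)(\rho+\kappa)/2-o(1)}.
\end{split}
\]
The mass distribution principle now gives the result, since $\eps$ is arbitrary.
\end{proof}

\section{Counting lattice points}\label{sec3}

Fix a unit vector $X_0\in\fv$, and let $\eta,b\in N$. The set $\eta^{-1}Lb$ consists of points $(X,Z)$ where $X$ runs over a translate of $\Lambda$ and, for each $X$, the coordinate $Z$ runs over a translate of $L\cap\fz$. Put
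\[
\begin{split}
\cX&=\{X\in\pi(\eta^{-1}Lb):|X-3RX_0|\leq R/2\},\\
\cP&=\{(X,Z)\in\eta^{-1}Lb:X\in\cX,\ |Z|\leq R^2\}.
\end{split}
\]
Throughout this section $R$ is large, and all estimates are uniform in $\eta$ and $b$. We have $\#\cX\asymp R^p$, $\#\cP\asymp R^{2\rho}$, and
\begin{equation}\label{annulus}
\tfrac54R\leq\|x\|\leq2R\qquad\text{for }x\in\cP .
\end{equation}

\subsection{Lattice points near the subspaces $\bF X$}

\begin{lem}\label{near}
Let $q\geq1$ and fix $K\geq1$. If $R$ is large enough and $1\leq D\leq2R$, then
\[
\#\{(X,Y)\in\cX\times\Lambda:|Y|\leq D,\ \dist(Y,\bF X)\leq K/R\}\ll R^pD^{2+2\rho-2\kappa}.
\]
\end{lem}

\begin{proof}
Since $\bF X$ has dimension $q+1$, there are $\ll D^{q+1}$ vectors $Y$ for each $X$. If $q=1$ or $p=q+1$, then $q+1=2+2\rho-2\kappa$ and we are done. In the remaining case we have $q=3$, $p\geq8$ and $\kappa=\rho$. So we must prove the bound $R^pD^2$.

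Put $\delta=D^{-1/2}$, so that $K/R\leq\delta$. Fix a nonnegative Schwartz function $f$ on $\fv$ such that $f\geq1$ on the ball of radius $2$ and $\widehat f$ is supported in the unit ball. Let $V=\bF X$. The number of $Y$ counted with $X$ is at most
\[
\sum_{Y\in\Lambda}f\bigl(D^{-1}Y_V+\delta^{-1}Y_{V^\perp}\bigr)\ll D^4\delta^{p-4}\,\#\{\varphi\in\Lambda^*:|\varphi_V|\leq D^{-1},\ |\varphi_{V^\perp}|\leq\delta^{-1}\},
\]
by Poisson summation, where $\Lambda^*\subset\fv$ is the dual lattice.

We now sum over $X\in\cX$. The vector $\varphi=0$ occurs for all $X$. There are $\ll\delta^{-p}$ nonzero $\varphi\in\Lambda^*$ which can occur. Fix one of them. The right side of \eqref{proj} is symmetric in the two vectors and $|\varphi|\gg1$, so $|\varphi_{\bF X}|\leq D^{-1}$ implies
\[
|X_{\bF\varphi}|=\frac{|X|\,|\varphi_{\bF X}|}{|\varphi|}\ll\frac RD .
\]
Since $R/D\geq1/2$, this holds for $\ll R^{p-4}(R/D)^4=R^pD^{-4}$ points of $\cX$. The total is therefore
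\[
\ll R^pD^4\delta^{p-4}\bigl(1+\delta^{-p}D^{-4}\bigr)=R^p\bigl(D^{6-p/2}+D^2\bigr)\ll R^pD^2,
\]
where the last step uses $p\geq8$.
\end{proof}

\subsection{Lattice points after inversion}

\begin{lem}\label{pairs}
The number of pairs $(x,x')\in\cP^2$ with $|\Phi(x)-\Phi(x')|\leq2R^{-3}$ is $\ll R^{4\rho-2\kappa}$.
\end{lem}

\begin{proof}
Let $x=(X,Z)$ and $x'=(X',Z')$ form such a pair. Put $u=\Phi(x)$ and $Y=X'-X\in\Lambda$. From the formula for $\iota$ and the identity $(\frac14|X|^2+J_Z)(\frac14|X|^2-J_Z)=\|x\|^4$ we get
\begin{equation}\label{u}
\|x\|^4u=-\bigl(\tfrac14|X|^2-J_Z\bigr)X,\qquad X=-\bigl(\tfrac14|X|^2+J_Z\bigr)u,
\end{equation}
and $|u|=|X|/\|x\|^2\asymp R^{-1}$. Apply the second identity to $x'$. The operator occurring in it has norm $\|x'\|^2\ll R^2$, so
\begin{equation}\label{star}
X'=-\bigl(\tfrac14|X'|^2+J_{Z'}\bigr)u+O(R^{-1}).
\end{equation}
We draw three conclusions from \eqref{star}.

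First, $x$ and $X'$ determine $J_{Z'}u$ up to $O(R^{-1})$. Since $|J_Wu|=|W||u|$ for $W\in\fz$, they leave $O(1)$ choices for $Z'$. In particular, there are $\ll R^{2\rho}\leq R^{4\rho-2\kappa}$ pairs with $Y=0$. From now on let $Y\neq0$.

Second, $u\in\bF X$ and this subspace is invariant under $J_{Z'}$. Hence
\begin{equation}\label{close}
\dist(Y,\bF X)\ll R^{-1}.
\end{equation}

Third, the inner product of \eqref{star} with $u$ gives $\ip{X'}{u}=-\frac14|X'|^2|u|^2+O(R^{-2})$. Multiplying by $\|x\|^4$ and using \eqref{u}, we obtain
\begin{equation}\label{slab}
\ip{Z}{[X,Y]}=-\tfrac14|X|^2\bigl(\ip XY+|Y|^2\bigr)+O(R^2).
\end{equation}

We claim that
\begin{equation}\label{bracket}
|[X,Y]|\gg R|Y| .
\end{equation}
Indeed, $|Z|\leq R^2$ and $|X|\asymp R$, so \eqref{slab} gives $|\ip XY|\leq|Y|^2+O(|[X,Y]|+1)$. By \eqref{proj} and \eqref{close},
\[
|X||Y|\leq|\ip XY|+|[X,Y]|+O(1)\leq|Y|^2+O\bigl(|[X,Y]|+1\bigr).
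\]
The definition of $\cX$ gives $|Y|\leq R\leq|X|/2$, so $R|Y|\ll|[X,Y]|+1$. As $|Y|\gg1$ and $R$ is large, the claim follows. If $q=0$, it shows that there is no pair with $Y\neq0$, and the proof is complete.

Let $q\geq1$, and fix $X$ and $Y$. By \eqref{slab} and \eqref{bracket}, the coordinate $Z$ lies in a slab of thickness $\ll R/|Y|$. It also lies in a translate of $L\cap\fz$ and satisfies $|Z|\leq R^2$. Since $R/|Y|\geq1$, there are $\ll R^{2q-1}/|Y|$ choices for $Z$. We group the vectors $Y$ according to $|Y|\asymp D$, where $1\leq D\leq2R$ is a power of $2$. By \eqref{close} and Lemma \ref{near}, the number of pairs with $Y\neq0$ is
\[
\ll\sum_D\frac{R^{2q-1}}{D}\,R^pD^{2+2\rho-2\kappa}\ll R^{p+2q}R^{2\rho-2\kappa}=R^{4\rho-2\kappa}.\qedhere
\]
\end{proof}

\begin{prop}\label{select}
There is a subset $\cG=\cG(\eta,b,R)$ of $\cP$ with $\#\cG\gg R^{2\rho}$ such that every ball of radius $R^{-3}$ in $\fv$ contains $\Phi(x)$ for $\ll R^{2\rho-2\kappa}$ points $x\in\cG$.
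\end{prop}

\begin{proof}
For $x\in\cP$, let $m(x)$ be the number of $x'\in\cP$ with $|\Phi(x)-\Phi(x')|\leq2R^{-3}$. By Lemma \ref{pairs}, the average of $m$ over $\cP$ is $\ll R^{2\rho-2\kappa}$. Let $\cG$ be the set where $m$ is at most twice its average. Then $\#\cG\geq\#\cP/2$. If a ball of radius $R^{-3}$ contains $\Phi(x)$ with $x\in\cG$, then it contains the images of at most $m(x)$ points of $\cP$.
\end{proof}

\section{Lower bound}\label{sec4}

\subsection{Construction of the tree}

Fix $\sigma\in\Gamma$ with $b=\sigma\infty\neq\infty$. Let $R_0$ be large and put $R_n=R_0+n$. The vertices of our tree are labelled by elements $g\in\Gamma$ which do not fix $\infty$, and the root is labelled by $\sigma$. For $g\in\cT_n$ with $\eta=g^{-1}\infty$, we put
\[
\beta(g)=B\bigl(g\infty,\lambda(g)/R_n\bigr),
\]
and we take as its children the elements
\[
g'=g\gamma\sigma\qquad\text{with }\gamma\in L\text{ and }\eta^{-1}\gamma b\in\cG(\eta,b,R_n).
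\]
By \eqref{annulus} we have $\gamma b\neq\eta$, so $g'\infty=g(\gamma b)$ lies in $N$ and the construction can be continued.

\begin{lem}\label{verify}
If $R_0$ is large enough, then $\beta(g')\subset\beta(g)$ for every child $g'$ of a vertex $g$, and the assumptions of Theorem \ref{tree} hold.
\end{lem}

\begin{proof}
Let $g\in\cT_n$. Write $R=R_n$, $\lambda=\lambda(g)$, $g'=g\gamma\sigma$ and $x=\gamma b$. By \eqref{annulus}, we have $\frac54R\leq d(x,\eta)\leq2R$. By \eqref{mob},
\[
d(g'y,g'\infty)=\frac{\lambda\,d(\sigma y,\sigma\infty)}{d(\gamma\sigma y,\eta)\,d(x,\eta)} .
\]
Multiply by $\|y\|$ and let $y\to\infty$. The first identity in \eqref{mob}, applied to $g'$ and to $\sigma$, gives
\[
\lambda(g')=\frac{\lambda\,\lambda(\sigma)}{d(x,\eta)^2}\asymp\lambda R^{-2}.
\]
This proves assumption (1). It also shows that $\beta(g')$ has radius $\ll\lambda R^{-3}$. Its center is at distance $\lambda/d(x,\eta)\leq\frac45\lambda/R$ from $g\infty$. Hence $\beta(g')\subset\beta(g)$.

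There are $\gg R^{2\rho}$ children by Proposition \ref{select}. Distinct points of $Lb$ are at $d$-distance $\gg1$. By \eqref{mob}, the centers of the children are at $d$-distance $\gg\lambda R^{-2}$ from each other, which is much larger than their radii. This proves (2).

Finally, let $V\subset\fv$ be a ball of radius $\lambda R^{-3}$. If $\pi(\beta(g'))$ meets $V$, then $\pi(g\gamma b)$ is within $O(\lambda R^{-3})$ of the center of $V$. By \eqref{hor}, the corresponding points $\Phi(\eta^{-1}\gamma b)$ form a set of diameter $O(R^{-3})$. This set is covered by $O(1)$ balls of radius $R^{-3}$. By Proposition \ref{select}, there are $\ll R^{2\rho-2\kappa}$ such children, which proves (3).
\end{proof}

\subsection{Excursions and dimension}

Let $\cF$ be the fractal set of this tree.

\begin{lem}\label{tent}
For every $\xi\in\cF$ there are times $T_0<T_1<\cdots$ with $T_{n+1}-T_n\to\infty$ such that
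\[
h(\xi,t)\geq\min\{t-T_n,\,T_{n+1}-t\}-O(1)\qquad\text{for }T_n\leq t\leq T_{n+1}.
\]
\end{lem}

\begin{proof}
Let $g_n\in\cT_n$ be the vertex with $\xi\in\beta(g_n)$, and put $T_n=-\log\lambda(g_n)$. By Lemma \ref{verify}, we have $T_{n+1}-T_n=2\log R_n+O(1)$. The cusp point $\zeta=g_n\infty$ satisfies $r_\zeta=e^{-T_n}$ and $d(\xi,\zeta)\leq e^{-T_n}/R_n$. Hence \eqref{depth} gives
\[
h(\xi,t)\geq h_\zeta(\xi,t)\geq-T_n-t+2\min\{t,\,T_n+\log R_n\}-O(1),
\]
which is the required inequality.
\end{proof}

\begin{prop}\label{lower}
We have $\cF\subset E$ and $\dim_H\cF\geq(\rho+\kappa)/2$.
\end{prop}

\begin{proof}
Let $\xi\in\cF$ and $H>0$. By Lemma \ref{tent}, the times $t\in[T_n,T_{n+1}]$ with $h(\xi,t)<H$ have measure at most $2H+O(1)$. Since $n=o(T_n)$, we get $\xi\in E$. The dimension bound follows from Lemma \ref{verify} and Theorem \ref{tree}.
\end{proof}

\subsection{Excursions at prescribed times}

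On a product, a second factor has to be in the cusp near the times $T_n$. As in \cite{Che,AGMS}, this requirement costs no dimension.

\begin{prop}\label{sparse}
Let $t_1<t_2<\cdots$ satisfy $t_{j+1}-t_j\to\infty$. Then the set of $\xi\in N$ with $h(\xi,t_j)\to\infty$ has Hausdorff dimension $p+q$.
\end{prop}

We first prove a lemma.

\begin{lem}\label{steer}
There is a constant $H_0$ such that the following hold for all $x\in N$ and $t\geq0$.
\begin{enumerate}
\item If $\Delta\geq h(x,t)$, then $h(y,t+\Delta)\leq H_0$ for at least half of the points $y\in B(x,e^{-t})$, in the sense of Lebesgue measure.
\item If $h(x,t)\leq H_0$, then there is a cusp point $\zeta$ with $d(x,\zeta)<e^{-t}/2$ and $r_\zeta\gg e^{-t}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a cusp point $\zeta\in N$, put $\ell_\zeta=(r_\zeta e^{-t-\Delta})^{1/2}$. By \eqref{depth},
\begin{align}
h_\zeta(y,t+\Delta)&=2\log\frac{\ell_\zeta}{\max\{e^{-t-\Delta},d(y,\zeta)\}}+O(1),\label{later}\\
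h_\zeta(y,t)&=\Delta+2\log\frac{\ell_\zeta}{\max\{e^{-t},d(y,\zeta)\}}+O(1).\label{earlier}
\end{align}
In this part of the proof the implied constants do not depend on $H_0$, which we take large. Call $\zeta$ \textit{relevant} if $h_\zeta(y,t+\Delta)>H_0$ for some $y\in B(x,e^{-t})$. By \eqref{later}, every such $y$ satisfies
\begin{equation}\label{core}
\max\{e^{-t-\Delta},d(y,\zeta)\}\ll e^{-H_0/2}\ell_\zeta .
\end{equation}
By \eqref{lip} we have $h_\zeta(y,t)\leq\Delta+C_0$. Then \eqref{earlier} gives $\ell_\zeta\ll\max\{e^{-t},d(y,\zeta)\}$, and \eqref{core} forces $\ell_\zeta\ll e^{-t}$.

By \eqref{later} and \eqref{core}, the set $\{y:h_\zeta(y,t+\Delta)>0\}$ contains a $d$-ball about $\zeta$ of radius $\asymp\ell_\zeta$. These balls are disjoint for distinct relevant $\zeta$, and they lie within $O(e^{-t})$ of $x$. Hence $\sum\ell_\zeta^{2\rho}\ll e^{-2\rho t}$, where the sum runs over the relevant cusp points. By \eqref{core}, the points $y\in B(x,e^{-t})$ with $h(y,t+\Delta)>H_0$ have measure $\ll e^{-\rho H_0}e^{-2\rho t}$. This proves (1).

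(2) The similarity $s=\tau_x\delta_{e^{-t}}$ maps $(0,0)$ to $(x,t)$. Since $h$ is proper on $\Gamma\backslash\HH$, we can write $s=\gamma g$, with $\gamma\in\Gamma$ and $g$ in a fixed compact set of isometries. Cusp points are dense, so for each such $g$ some horoball of our family is mapped by $g^{-1}$ to a horoball based in $\{\|y\|<1/2\}$. The base point and the size of the image depend continuously on $g$. By compactness, the size can be taken $\gg1$. Now apply $s$, which multiplies distances and sizes by $e^{-t}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sparse}]
Put
\[
m_j=\min\{t_j-t_{j-1},\,t_{j+1}-t_j\}^{1/2}\qquad\text{and}\qquad s_j=t_j-m_j .
\]
Then $m_j\to\infty$ and $j+\sum_{i\leq j}m_i=o(t_j)$. For $j\geq j_0$, with $j_0$ large, we construct a finite family of balls $B(x,e^{-s_j})$ whose centers are $3e^{-s_j}$-separated and satisfy $h(x,s_j)\leq H_0$. For $j=j_0$ we take one such ball, which exists by Lemma \ref{steer}(1) with $t=0$.

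Given a ball $B(x,e^{-s_j})$ of stage $j$, take $\zeta$ from Lemma \ref{steer}(2). Then $B(\zeta,2e^{-t_j})\subset B(x,e^{-s_j})$. By \eqref{depth},
\begin{equation}\label{deep}
h(y,t_j)\geq m_j-O(1)\qquad\text{for }y\in B(\zeta,2e^{-t_j}).
\end{equation}
By \eqref{lip}, we also have $h(\zeta,t_j)\leq H_0+C_0+m_j\leq s_{j+1}-t_j$. So Lemma \ref{steer}(1) provides $\gg e^{2\rho(s_{j+1}-t_j)}$ points $y\in B(\zeta,e^{-t_j})$ which are $3e^{-s_{j+1}}$-separated and satisfy $h(y,s_{j+1})\leq H_0$. These are the centers of stage $j+1$. Their balls lie in $B(\zeta,2e^{-t_j})$. By \eqref{deep}, every point $\xi$ of the resulting Cantor set satisfies $h(\xi,t_j)\to\infty$.

Let $\nu$ be the measure obtained by dividing the mass equally at each stage. A ball of stage $j+1$ has mass at most
\[
\exp\Bigl(-2\rho\sum_{i=j_0}^{j}(s_{i+1}-t_i)+O(j)\Bigr)=e^{-2\rho s_{j+1}+o(t_j)} .
\]
A $d$-ball of radius $r\in[e^{-s_{j+1}},e^{-s_j}]$ meets $\ll(re^{s_{j+1}})^{2\rho}$ of them. Since $s_j/t_j\to1$, its mass is at most $r^{2\rho-o(1)}$. By Lemma \ref{compare}(2), a Euclidean ball of radius $r$ has mass at most $r^{2\rho-q-o(1)}=r^{p+q-o(1)}$. The mass distribution principle completes the proof.
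\end{proof}

\section{Upper bound}\label{sec5}

\subsection{A covering estimate}

The next proposition is a form of the covering estimate in \cite{EKP}. We include a short proof, which uses a height function in the manner of \cite{EMM,KKLM}.

\begin{prop}\label{cover}
For every $\eps>0$ there is $H>0$ with the following property. For $x_0\in N$ and $0\leq\Theta\leq T$, the set
\[
\{\xi\in B(x_0,1):\Theta_H(\xi,T)\geq\Theta\}
\]
is covered by $O(e^{(2\rho+\eps)T-\rho\Theta})$ $d$-balls of radius $e^{-T}$. The implied constant may depend on $\eps$ and $x_0$.
\end{prop}

\begin{proof}
Let $\Delta\geq1$ be a parameter. We build a tree of points of $\HH$ with root $(x_0,0)$. The children of $(x,t)$ are the points $(y,t+\Delta)$, where $y$ runs over a maximal $e^{-t-\Delta}$-separated subset of $B(x,e^{-t})$. A $d$-ball of radius $r\geq e^{-t-\Delta}$ contains $\ll(re^{t+\Delta})^{2\rho}$ of these points $y$. By \eqref{lip}, each child is within distance $A=\Delta+C_0$ of its parent.

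Suppose that $h(x,t)>A$. Then $(x,t)$ and its children lie in a single horoball, based at some $\zeta\in N$. By \eqref{depth},
\begin{equation}\label{contract}
\sum_y\frac{e^{\rho h(y,t+\Delta)}}{e^{\rho h(x,t)}}\ll e^{-\rho\Delta}\sum_y\left(\frac{\max\{e^{-t},d(x,\zeta)\}}{\max\{e^{-t-\Delta},d(y,\zeta)\}}\right)^{2\rho}\ll\Delta e^{\rho\Delta}.
\end{equation}
Indeed, if $d(x,\zeta)\geq2e^{-t}$, each ratio in the second sum is at most $2$. Otherwise, split the sum into $O(\Delta)$ dyadic ranges of the denominator. Each range contributes $\ll e^{2\rho\Delta}$.

Put $W=\exp(\rho\max\{h,2A\})$, and call a vertex \textit{deep} if $h\geq3A$ there. The children of a deep vertex have $h\geq2A$, and the children of a vertex with $h\leq A$ have $h\leq2A$. Together with \eqref{contract}, this gives a constant $C$, independent of $\Delta$, such that
\[
\sum_yW(y,t+\Delta)\leq
\begin{cases}
C\Delta e^{\rho\Delta}\,W(x,t)&\text{if $(x,t)$ is deep,}\\
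C\Delta e^{2\rho\Delta}\,W(x,t)&\text{in any case.}
\end{cases}
\]
For a vertex $\omega$ of level $m$, let $n(\omega)$ be the number of its deep ancestors at levels $0,\dots,m-1$. By induction on $m$,
\[
\sum_\omega e^{\rho\Delta n(\omega)}W(\omega)\leq(C\Delta e^{2\rho\Delta})^m\,W(x_0,0).
\]

Take $H=4A$ and $m=\lceil T/\Delta\rceil$. For each $\xi\in B(x_0,1)$ there is a branch $(x_j,j\Delta)$ with $d(\xi,x_j)\leq e^{-j\Delta}$ for all $j$. If $h(\xi,t)\geq H$ for some $t\in[j\Delta,(j+1)\Delta]$, then $(x_j,j\Delta)$ is deep. So $\Theta_H(\xi,T)\geq\Theta$ implies $\Delta n(\omega)\geq\Theta$ for the vertex $\omega$ of level $m$ on this branch. Since $W\geq1$, there are at most $(C\Delta e^{2\rho\Delta})^me^{-\rho\Theta}W(x_0,0)$ such vertices. It remains to choose $\Delta$ with $C\Delta\leq e^{\eps\Delta}$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
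The second inequality in \eqref{goal} follows from Proposition \ref{lower}. For the first, fix $0<\eps<1$ and take $H$ from Proposition \ref{cover}. The set $E$ is contained in a countable union of sets
\[
E'=\{\xi\in B(x_0,1):\Theta_H(\xi,T)\geq(1-\eps)T\text{ for all }T\geq T'\}.
\]
Put $\rho'=\rho+(1+\rho)\eps$. For all small $r$, the set $E'$ is covered by $O(r^{-\rho'})$ $d$-balls of radius $r$. By Lemma \ref{compare}(1), it is covered by $O(r^{-\rho'})$ Euclidean balls of radius $r$, and also by $O(r^{-\rho'-p})$ Euclidean balls of radius $r^2$. Its upper box dimension is therefore at most $\min\{\rho',(\rho'+p)/2\}$. Letting $\eps\to0$, we get
\[
\dim_PE\leq\min\Bigl\{\rho,\frac{\rho+p}{2}\Bigr\}=\frac{\rho+\kappa}{2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
We attach an index $i$ to the objects of the $i$-th factor, and let $w_i>0$ be the speed of the $i$-th flow in $\HH_i$. Put $M=\sum_i(p_i+q_i)$ and
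\[
\Omega=\Bigl\{(\xi_1,\dots,\xi_k)\in\prod_iN_i:\ \max_ih_i(\xi_i,w_iu)\to\infty\text{ as }u\to\infty\Bigr\}.
\]
Divergence depends only on the endpoints of the geodesic rays, and it is invariant under $\prod_i\Gamma_i$. The translates of $\prod_iN_i$ under this group cover the product of the boundaries. Hence the codimension in the theorem equals $M-\dim_H\Omega$.

We first bound $\dim_H\Omega$ from below. Assume that $c(G_1)=\min_ic(G_i)$, and let $\cF\subset N_1$ be the set of Section \ref{sec4}. Fix $\xi_1\in\cF$, take the times $T_n$ from Lemma \ref{tent}, and put $t_n=w_2T_n/w_1$. Let $\xi_2$ satisfy $h_2(\xi_2,t_n)\to\infty$. If $h_1(\xi_1,w_1u)$ stays bounded along a sequence $u\to\infty$, then along this sequence $w_2u$ stays at bounded distance from $\{t_n\}$, and so $h_2(\xi_2,w_2u)\to\infty$. Thus $(\xi_1,\xi_2,\dots,\xi_k)\in\Omega$ for all $\xi_3,\dots,\xi_k$.

By Proposition \ref{sparse}, the fiber of $\Omega$ over each $\xi_1\in\cF$ has dimension $M-p_1-q_1$. The slicing inequality for Hausdorff measures \cite[2.10.25]{Fed} says that a set whose fibers over $\cF$ all have dimension at least $s$ has dimension at least $\dim_H\cF+s$. With Proposition \ref{lower}, this gives $\dim_H\Omega\geq M-c(G_1)$.

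We now bound $\dim_H\Omega$ from above. It suffices to work in a product of unit $d$-balls. Let $e_i=1$ if $q_i=0$ and $e_i=2$ otherwise, so that $c_-(G_i)=\rho_i/e_i$. Fix $0<\eps<1$, and take $H$ so that Proposition \ref{cover} holds in every factor. By that proposition and Lemma \ref{compare}(1), the points $\xi_i$ with $\Theta_H(\xi_i,R/e_i)\geq\Theta_i$ are covered by
\begin{equation}\label{factor}
O\bigl(e^{(p_i+q_i+\eps)R-\rho_i\Theta_i}\bigr)
\end{equation}
Euclidean balls of radius $e^{-R}$.

Let $(\xi_1,\dots,\xi_k)\in\Omega$ and put $\theta_i(u)=\Theta_H(\xi_i,w_iu)/(w_iu)\in[0,1]$. By the definition of $\Omega$, we have $\sum_i\theta_i(u)\geq1-o(1)$ as $u\to\infty$. A change of variables in each term gives
\[
\int_1^U\sum_i\theta_i\Bigl(\frac{R}{e_iw_i}\Bigr)\frac{dR}{R}=\int_1^U\sum_i\theta_i(u)\,\frac{du}{u}+O(1)\geq(1-o(1))\log U .
\]
The sum on the left changes by $O(1/R)$ when $R$ changes by at most $1$. Hence it exceeds $1-\eps$ for infinitely many integers $R$. For such $R$, the integers $\Theta_i=\lfloor\Theta_H(\xi_i,R/e_i)\rfloor$ lie in $[0,R]$ and satisfy
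\[
\sum_i\rho_i\Theta_i\geq(1-\eps)R\min_ic_-(G_i)-\sum_i\rho_i .
\]
For each integer $R$ there are at most $(R+1)^k$ tuples $(\Theta_i)$ with these properties. For each of them, take the product of the covers \eqref{factor}. Every point of $\Omega$ is covered in this way for infinitely many $R$. The sum of the $s$-th powers of the diameters of all the covering sets converges if
\[
s>M+k\eps-(1-\eps)\min_ic_-(G_i).
\]
Letting $\eps\to0$, we conclude that $\dim_H\Omega\leq M-\min_ic_-(G_i)$.
\end{proof}

\end{document}
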